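\documentclass[nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\heading}[1]{\vskip 0.2cm\noindent\emph{\textbf{#1:}}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\eop}{\hfill$\square$\vskip 0.1cm}

\begin{document}

\title{On the final state of vacuum black holes in nine dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nine dimensional vacuum Einstein equations with squashed seven-spheres as symmetry orbits. We prove that every asymptotically flat solution with a trapped sphere and no antitrapped spheres has a regular exterior and a complete null infinity, and converges to a Schwarzschild-Tangherlini black hole. No smallness is assumed. The result extends to all quaternionic and octonionic Hopf fibrations. It also holds for finite-mass data asymptotic to the $Spin(7)$ cone, where the final state is the black hole with a squashed horizon. The proof uses a monotone substitute for the Hawking mass and a boost along the event horizon.
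\end{abstract}

\maketitle

\noindent\emph{\textbf{Introduction and setup:}}
A black hole is expected to settle down to a stationary state, however violently it was formed. For large data this has been established for spherically symmetric scalar fields \cite{chr,dr}. In vacuum, spherical symmetry leaves no dynamics, but Bizo\'n, Chmaj and Schmidt \cite{bcs} observed that in five dimensions one may let the orbits be homogeneously squashed. For their model Dafermos and Holzegel \cite{dh} proved that a trapped sphere implies a complete null infinity. Holzegel \cite{h} then proved, with decay rates, that small biaxial perturbations of the Schwarzschild-Tangherlini solution converge to a solution of the same family. Both proofs rest on the monotonicity of the Hawking mass.

The nine dimensional model is due to Bizo\'n, Chmaj, Rostworowski, Schmidt and Tabor \cite{src}. Its black hole is linearly stable \cite{src,gh,ik}, and the simulations in \cite{src} indicate nonlinear asymptotic stability. However, as pointed out there, the potential is unbounded below and the Hawking mass is not monotone. The argument of \cite{dh} therefore fails, and it was left open whether the exterior of a black hole even stays regular. Later work treated the solitons of the model \cite{bcgp} and the time-symmetric Penrose inequality \cite{kk}. In this note we determine the evolution of black hole exteriors for data of any size.

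Consider a Hopf fibration of $S^n$ with fibre $S^q$ and base of dimension $p=n-q$, where $(p,q)=(4j,3)$ with $j\ge1$, or $(p,q)=(8,7)$. Split the unit round metric into horizontal and vertical parts, $h_H+h_V$, and put
\begin{equation}\label{metric}
g=-\Omega^2du\,dv+r^2h_\phi,\qquad
h_\phi=e^{(\beta-\alpha)\phi}h_H+e^{-2\alpha\phi}h_V,\qquad
\alpha=\sqrt{\frac pq},\quad \beta=\frac{p+2q}{\sqrt{pq}},
\end{equation}
where $\Omega,r,\phi$ depend on $(u,v)$. The model of \cite{src} is $(p,q)=(4,3)$, with $\phi=\sqrt3B$. The scalar curvature of $h_\phi$ is $nS(\phi)$, where \cite{besse}
\begin{equation}\label{S}
nS=q(q-1)e^{2\alpha\phi}+p(p+3q-1)e^{(\alpha-\beta)\phi}-pq\,e^{-2\beta\phi}.
\end{equation}
With $\rho=\ln r$ and $\omega=\ln(r^n\Omega^2)$, the vacuum equations consist of the constraints
\begin{equation}\label{ray}
(\Omega^{-2}r_u)_u=-r\Omega^{-2}\phi_u^2,\qquad
(\Omega^{-2}r_v)_v=-r\Omega^{-2}\phi_v^2,
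\end{equation}
and the wave equations for $X=(\rho,\phi,\omega)$,
\begin{equation}\label{wave}
\rho_{uv}=-n\rho_u\rho_v-\frac{\Omega^2S}{4r^2},\quad
\phi_{uv}=-\frac n2(\rho_u\phi_v+\rho_v\phi_u)+\frac{\Omega^2S'}{8r^2},\quad
\omega_{uv}=-n(\rho_u\rho_v+\phi_u\phi_v).
\end{equation}
The wave equations propagate the constraints for any function $S$.

Our starting point is an identity, checked by comparing the coefficients of the three exponentials in (\ref{S}):
\begin{equation}\label{W}
S=(n-1)W^2-(1+c)W'^2,\qquad
W=\frac{\beta e^{\alpha\phi}+\alpha e^{-\beta\phi}}{\alpha+\beta},\qquad
c=\frac{n(q-1)(p+4q)}{(p+2q)^2}>0.
\end{equation}
We call this the \emph{round case}. On $S^7$ we may instead centre $\phi$ at the second Einstein metric. To do so, put $B=\frac17\ln5+\phi/\sqrt3$, multiply $h_\phi$ by $9\cdot5^{-10/7}$, and rescale $r$ to compensate. Then (\ref{ray})--(\ref{W}) hold with the same $W$ but with $c=0$. We call this the \emph{squashed case}. In both cases
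\begin{equation}\label{fibre}
S+\tfrac\alpha2S'\ge C^{-1}W^2,
\end{equation}
because the left side is a positive combination of $e^{2\alpha\phi}$ and $e^{-2\beta\phi}$. In the round case it equals $(q-1)e^{2\alpha\phi}+pe^{-2\beta\phi}$.

The static black holes with $\phi=0$ are
\begin{equation}\label{ST}
g=-A_+d\tau^2+2\,d\tau\,dr+r^2h_0,\qquad A_+=1-(r_+/r)^{n-1}.
\end{equation}
In the round case this is the Schwarzschild-Tangherlini solution. In the squashed case it is the second static solution of \cite{src}, which is asymptotic to the $Spin(7)$ cone.

Let $A=|\nabla r|^2=-4\Omega^{-2}r_ur_v$ and $k=(n-1)/2$. In place of the Hawking mass $m=r^{n-1}(1-A)$ we use
\begin{equation}\label{M}
M=r^{n-1}(1-a),\qquad a=A/W(\phi)^2.
\end{equation}
We prescribe smooth data, satisfying the constraints, on $\Sigma=\{u+v=0,\ v\ge0\}$, and assume:
\begin{itemize}
\item[(i)] $r_u<0<r_v$ for $v>0$, while $r\to\infty$ and $r_v/r_u\to-1$ as $v\to\infty$;
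\item[(ii)] $M_\infty=\sup_\Sigma M$ is finite, and the boundary sphere $v=0$ has radius $r_0>0$ and mass $M_0>0$.
\end{itemize}
Since $M-m=O(r^{n-1}\phi^2)$ for small $\phi$, the conditions at infinity hold for asymptotically flat data. If the boundary is marginally trapped ($r_v=0$), then $M_0=r_0^{n-1}>0$ automatically. The maximal future development is a relatively open past subset $\mathcal Q$ of $\{u\le0,\ u+v\ge0\}$. We say that a ray $u=const$ \emph{escapes} if it lies in $\mathcal Q$ for all $v\ge-u$ and $r\to\infty$ along it.

\begin{thm}
Assume (i) and (ii), in the round or the squashed case. Suppose that some outgoing ray does not escape, as happens when the boundary is marginally trapped. Then there is a first such ray $u=u_H$, the event horizon, and the following hold.
\begin{itemize}
\item[(a)] The whole region $\{u\le u_H,\ u+v\ge0\}$ lies in $\mathcal Q$. The horizon is future complete, and its radius tends to a finite limit $r_+$. Null infinity is future complete: Bondi time tends to infinity as $u\to u_H$.
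\item[(b)] Write $g=-Ae^{2\sigma}d\tau^2+2e^\sigma d\tau\,dr+r^2h_\phi$ with $\sigma=0$ on the horizon. Then $\tau$ is unbounded and
\[
\sup\big(|\phi|+|\sigma|+|A-A_+|\big)\to0\qquad\mbox{as }\tau\to\infty,
\]
where the supremum is over the entire ingoing ray from $\Sigma$ to the horizon.
\item[(c)] The mass $M$ on the horizon increases to $r_+^{n-1}$, and the Bondi mass decreases to the same limit. In particular $M_0\le r_+^{n-1}\le M_\infty$.
\end{itemize}
\end{thm}

The theorem covers every asymptotically flat solution that has no antitrapped spheres and develops a trapped one. Indeed, pass a spacelike slice through the trapped sphere, let it agree with the original slice far out, and cut it at the outermost marginally trapped sphere. We shall also see that $M_0\le M\le M_\infty$ throughout the exterior. For a small perturbation of (\ref{ST}) the final black hole is thus close to the original one, which is the asymptotic stability suggested in \cite{src}.

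\heading{A monotone mass}
Superpotentials such as $W$ are familiar from positive energy theorems \cite{bt}. For $c=0$, $W$ is the superpotential of the $Spin(7)$ metric \cite{gpp}. Let $w=W'/W$. This function increases from $-\beta$ to $\alpha$, with $w(0)=0$ and $w'(0)=\alpha\beta$. Equations (\ref{ray}) and (\ref{wave}) give
\begin{equation}\label{Av}
r_{uv}=-\frac{\Omega^2}{4r}\big(S-(n-1)A\big),\qquad
A_v=\frac{r_v}r\big(S-(n-1)A\big)+\frac{4r\,r_u}{\Omega^2}\phi_v^2.
\end{equation}
Inserting this into (\ref{M}), using (\ref{W}) and completing the square, we obtain
\begin{equation}\label{Mv}
M_v=r^{n-2}\left[-\frac{4r_u}{\Omega^2W^2}(r\phi_v+wr_v)^2+\Big(c+\frac M{r^{n-1}}\Big)w^2r_v\right],
\end{equation}
and the same formula with $u$ and $v$ exchanged.

Call a piecewise smooth curve \emph{outward} if $du\le0\le dv$ and $r_u\le0\le r_v$ along it. By (\ref{Mv}), a mass that is positive at the start of such a curve stays positive and is nondecreasing. More precisely, with $s=\ln r$,
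\begin{equation}\label{mono}
d\ln M\ge w^2ds,\qquad\mbox{and}\qquad
\frac{dM}{ds}\ge e^{2ks}\left[a(\phi_s+w)^2+cw^2\right]\quad\mbox{where }a>0.
\end{equation}
In the second inequality the $u$ and $v$ contributions have been combined by the Cauchy-Schwarz inequality.

\begin{lem}\label{far}
Let an outward curve start at $r=r_0$ with $M=M_0>0$, and let $M\le M_\infty$ along it. There are constants $R_0$ and $C$, depending only on $r_0,M_0,M_\infty$, such that on the part $r\ge R_0$
\[
a\ge\tfrac12,\qquad |\phi|\le Cr^{-k},\qquad \int\big(r^n\phi_r^2+r^{n-2}\phi^2\big)dr\le C.
\]
\end{lem}
\pf
Put $Z=e^{ks}\phi$ and $G=e^{ks}(\phi_s+w)$, and fix a small $\delta>0$. Choose $s_1$ so large that $a\ge\frac12$ for $s\ge s_1$. Then $\int_{s_1}G^2ds\le2M_\infty$ by (\ref{mono}). Increasing $s_1$, we may also assume $\int_{s_1}|\phi_s+w|\,ds\le\delta$.

Since $\int w^2ds\le\ln(M_\infty/M_0)$, we have $|\phi|\le\delta$ somewhere in an interval $[s_1,s_2]$ of fixed length. As $\phi w\ge0$, we have $|\phi|_s\le|\phi_s+w|$. Hence $|\phi|\le2\delta$ for $s\ge s_2$, and we take $R_0=e^{s_2}$. On this range $w/\phi$ is close to $\alpha\beta$, and
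\[
Z_s=G-(w/\phi-k)Z.
\]
If $c>0$, then (\ref{mono}) bounds $\int Z^2ds$ directly. If $c=0$, then $\alpha\beta=\frac{10}3$ and $k=3$. So $w/\phi-k\ge\frac14$ for small $\delta$, which gives $(Z^2)_s\le4G^2-\frac14Z^2$ and again bounds $\int Z^2ds$. In both cases $Z$ is bounded in $H^1(ds)$, and the lemma follows.
\eop

By (\ref{ray}) and (i), $r_u<0$ in $\mathcal Q$ for $v>0$. Let $\mathcal R$ be the set of points of $\mathcal Q$ in whose causal past $r_v\ge0$. Every point of $\mathcal R$ is reached from the boundary of $\Sigma$ by an outward curve, which follows $\Sigma$ and then an outgoing ray. The curve can be continued back to $\Sigma$ along an ingoing ray. Therefore
\begin{equation}\label{bounds}
M_0\le M\le M_\infty\qquad\mbox{in }\mathcal R,
\end{equation}
and Lemma \ref{far} applies to all null segments in $\mathcal R\cap\{r\ge R_0\}$.

\heading{Static solutions}
With $y=const-u$, and with $z$ a coordinate labelling the ingoing rays, the system (\ref{wave}) reads
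\begin{equation}\label{sys}
X_{yz}=\Gamma(X_y,X_z)+F(X),\qquad F=\tfrac18e^{\omega-(n+2)\rho}\,(2S,-S',0),
\end{equation}
where $\Gamma$ is a constant bilinear map. We do not know in advance that $\phi$ is bounded on the horizon. So, for $\phi_h\in[-\infty,\infty]$, we introduce
\[
\bar S(\phi)=\lim_{\theta\to\phi_h}S(\theta+\phi)/W(\theta)^2.
\]
The limit exists locally uniformly with all derivatives, and $\bar S+\frac\alpha2\bar S'>0$ by (\ref{fibre}).

Replace $S$ by $\bar S$ in (\ref{sys}), and call the resulting source $\bar F$. Let $\bar X$ be the solution that depends only on $\xi=yz$ and equals $(\ln r_+,0,n\ln r_+)$ at $\xi=0$. It solves $(\xi\bar X')'=\xi\Gamma(\bar X',\bar X')+\bar F(\bar X)$. A contraction argument for the integrated equation gives an analytic solution on a maximal interval $[0,\xi_*)$. The constraints hold on the axes, hence everywhere.

The two dimensional metric of this solution is $-N^2dt^2+d\ell^2$, where $N=\Omega\sqrt\xi$, $t=\frac12\ln(z/y)$ and $d\ln\xi=2\,d\ell/N$. At $\ell=0$ we have $N=0$ and $\dot N=1$, the dot denoting $d/d\ell$. The field equations become
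\begin{equation}\label{static}
(r^n\dot N)^\cdot=0,\quad
(Nr^n\dot\rho)^\cdot=Nr^{n-2}\bar S,\quad
(Nr^n\dot\phi)^\cdot=-\tfrac12Nr^{n-2}\bar S',\quad
(\dot r/N)^\cdot=-r\dot\phi^2/N.
\end{equation}

\begin{lem}\label{grow}
If $\dot r\ge0$ on $[0,\xi_*)$, then $\xi_*=\infty$ and $r\to\infty$.
\end{lem}
\pf
We have $\dot N=(r_+/r)^n$, so $N\le\ell$. On a bounded range of $\ell$, the last equation in (\ref{static}) bounds $\dot r$ and $\int\dot\phi^2d\ell$. Hence $r$ and $\phi$ are bounded, and so is $\dot\phi$ by the third equation. The solution thus exists for all $\ell$, and $N\le\ell$ gives $\xi_*=\infty$.

Suppose that $r$ is bounded. Then $N$ is comparable to $\ell$. The last equation gives $\dot r\ge N\int_\ell^\infty r\dot\phi^2N^{-1}d\ell'$. Integrating this, we find $\int\ell\dot\phi^2d\ell<\infty$, so $|\phi|=O(\sqrt{\ln\ell})$. On the other hand,
\[
\big(Nr^n(\dot\rho-\alpha\dot\phi)\big)^\cdot=Nr^{n-2}\big(\bar S+\tfrac\alpha2\bar S'\big)>0.
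\]
Hence $\dot\rho-\alpha\dot\phi\ge(C\ell)^{-1}$ for $\ell\ge1$, and $-\phi$ grows at least logarithmically. This is a contradiction.
\eop

If $\phi_h$ is finite, the substitutions $\phi\to\phi_h+\phi$ and $\Omega\to\Omega/W(\phi_h)$ turn $\bar X$ into a solution of the original equations. It satisfies (\ref{static}) with $S$ in place of $\bar S$. The next lemma is a one dimensional form of the conformal doubling argument of \cite{bm}.

\begin{lem}\label{unique}
If $\phi_h$ is finite, $\dot r\ge0$ and $M$ is bounded, then $\phi_h=0$ and this solution is (\ref{ST}).
\end{lem}
\pf
The curve $t=const$ is outward and starts with $M=r_+^{n-1}$. So $M$ increases to a limit $\bar M$, and Lemma \ref{far} applies. Since $\dot r=W\sqrt a$, we get
\[
\dot r\to1,\qquad W-\dot r=\big(\tfrac12\bar M+o(1)\big)r^{1-n}.
\]
The lapse $N$ is bounded. Rescale $t$ so that $N\to1$, and write $r^n\dot N=k\mu$ with a constant $\mu>0$. Then $1-N=(\frac12\mu+o(1))r^{1-n}$. Eliminating $\ddot r$ between the second and last equations in (\ref{static}) gives
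\[
(n-1)\mu\,\dot r/N=(n-1)W^2M+r^{n-1}\big[r^2\dot\phi^2-(1+c)W'^2\big].
\]
By Lemma \ref{far} the last term tends to zero along a sequence, so $\mu=\bar M$.

A metric $d\ell^2+r^2h_\phi$ is scalar flat exactly when $2r\ddot r=S-(n-1)\dot r^2-r^2\dot\phi^2$. For any such metric, (\ref{W}) gives
\begin{equation}\label{witten}
\big(E\,(W-\dot r)\big)^\cdot=\frac E{2r}\big[(r\dot\phi+W')^2+cW'^2\big],\qquad
E=r^k\exp\Big(k\int W\frac{d\ell}r\Big).
\end{equation}
Our spatial metric is scalar flat and $N$ is harmonic. Its two multiples by $\big((1\pm N)/2\big)^{2/k}$ are therefore scalar flat. Glue them along the horizon, and orient the result from the minus end to the plus end. The new radius is $\big((1\pm N)/2\big)^{1/k}r$, and its derivative with respect to the new arclength is
\[
\pm\dot r+\frac{r\dot N}{k(1\pm N)}.
\]
Both are continuous across the horizon, so we can apply (\ref{witten}) to the glued metric.

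At the minus end the radius tends to $0$, its derivative tends to $1$, and $E\to0$. At the plus end $E=O(r^{n-1})$, while the difference between $W$ and the derivative of the radius is $\frac12(\bar M-\mu+o(1))r^{1-n}=o(r^{1-n})$. The monotone quantity in (\ref{witten}) thus tends to zero at both ends, and the right side vanishes identically. The operator $r\,d/d\ell$ is conformally invariant, so the two halves give $\pm r\dot\phi+W'=0$. Hence $W'=0$, that is $\phi=0$. Then $M$ is constant, and the solution is (\ref{ST}).
\eop

\heading{Boosting along a light ray}
As in \cite{dr}, we extract information from the horizon by means of the red-shift. Here it is used to show that ever larger boosts of the solution converge to one of the static solutions $\bar X$. We need an elementary estimate.

\begin{lem}\label{goursat}
Given $C_0$ and $L$, there are $d_0>0$ and $C$ with the following property. Let $Y$ be smooth on $[0,y_1]\times[0,z_1]$, with $y_1,z_1\le L$. Suppose that, for a constant $\eta\ge0$,
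\[
|Y_{yz}|\le C_0\big(|Y_y||Y_z|+|Y_y|+|Y_z|+|Y|\big)+\eta\qquad\mbox{wherever }|Y|\le1,
\]
and that $d=|Y(0,0)|+\int|Y_y(y,0)|dy+\int|Y_z(0,z)|dz+\eta\le d_0$. Then
\[
\sup|Y|+\iint|Y_{yz}|\,dy\,dz+\int\sup_y|Y_z|\,dz\le Cd.
\]
\end{lem}
\pf
Let $\lambda=6C_0+1$, and let $I$ be the integral of $e^{-\lambda(y+z)}|Y_{yz}|$ over $[0,y']\times[0,z_1]$. Express $Y,Y_y,Y_z$ through their data and $Y_{yz}$. Their absolute values then have weighted integrals at most $(d+I)/\lambda$. Each of $\sup|Y|$, $\int\sup_z|Y_y|dy$ and $\int\sup_y|Y_z|dz$ is at most $d+e^{2\lambda L}I$. As long as $|Y|\le1$, we obtain
\[
I\le\tfrac12(d+I)+C_0\big(d+e^{2\lambda L}I\big)^2+d.
\]
For small $d$, continuity in $y'$ gives $I\le Cd$ and $|Y|<1$ up to $y'=y_1$.
\eop

In particular, let $X$ solve (\ref{sys}) on a rectangle with initial corner $P$. After rescaling to the unit square, the lemma applies to $Y=X-X(P)$, with $\eta$ equal to the area of the rectangle times $\sup_{|X-X(P)|\le1}|F|$. We refer to this as the \emph{small rectangle estimate}.

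\begin{prop}\label{boost}
Let the ray $u=u_*$, $v_1\le v<v_*\le\infty$, with $u_*+v_1>0$, lie in $\mathcal R$. Suppose that $r\to r_+<\infty$ along it.
\begin{itemize}
\item[(A)] If the ray has finite affine length, then $r$ is bounded and $X_{uv}$ is integrable on some strip $[u_1,u_*]\times[v_2,v_*)$ with $u_1<u_*$.
\item[(B)] If it has infinite affine length, then $r$ is unbounded on every such strip. For every $R>r_+$,
\[
\sup\big(|\phi|+|\phi_u/r_u|+|M-r_+^{n-1}|\big)\to0\qquad\mbox{as }v\to v_*,
\]
where the supremum is over the ingoing segment joining $r=R$ to the ray. Moreover, $\int\Omega^2|r_u|^{-1}dv=\infty$ along the ray.
\end{itemize}
\end{prop}
\pf
Use the coordinates $y=u_*-u$ and $z=\int_{v_1}^v\Omega^2(u_*,v')dv'$. This changes $\omega$ only by a function of $v$. On $y=0$ we now have $\Omega=1$ and $\omega=n\rho$, and $z$ is an affine parameter. There $r_{zz}=-r\phi_z^2$ and $r_z\ge0$, so
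\begin{equation}\label{flux}
\int(1+z)\,r\phi_z^2\,dz\le r_z(0,0)+r_+.
\end{equation}
If the range of $z$ is finite, $X_z$ is integrable along the ray. Choose $v_2$ close to $v_*$, and then $u_1$ close to $u_*$. The small rectangle estimate gives (A). From now on the range of $z$ is infinite.

\emph{Step 1: transversal derivatives.} By (\ref{flux}) and the monotonicity of $r$,
\begin{equation}\label{dyadic}
\int_T^{2T}|X_z(0,z)|\,dz\to0\qquad\mbox{as }T\to\infty.
\end{equation}
Put $\Lambda(T)=T\,W(\phi(0,T))^2$. Since $w$ is bounded, (\ref{dyadic}) gives $\Lambda(2T)\ge\frac32\Lambda(T)$ for large $T$. Since $|S|+|S'|\le CW^2$, we have $|F|\le C\Lambda(T)/T$ wherever $|X-X(0,T)|\le1$. We claim that there are $T_1,K,\delta>0$ such that
\begin{equation}\label{red}
|X_y(y,T)|\le K\Lambda(T)\qquad\mbox{for }T\ge T_1,\quad 0\le y\le\delta/\Lambda(T).
\end{equation}
Assume this for one value of $T$. On $[0,\delta/\Lambda(T)]\times[T,2T]$ the small rectangle estimate applies with
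\[
d\le(K+C)\delta+\int_T^{2T}|X_z(0,z)|\,dz,
\]
provided the right side is small. Gronwall's inequality for (\ref{sys}) in the variable $z$ then gives
\[
|X_y(y,2T)|\le e^{Cd}(K+C)\Lambda(T),
\]
with $C$ independent of $K,\delta,T$. First choose $T_1$ large. Next choose $K\ge10C$ so large that (\ref{red}) holds for $T_1\le T\le2T_1$ and all small $\delta$. Finally choose $\delta$ so small that $e^{Cd}\le\frac54$. The right side is then at most $\frac32K\Lambda(T)\le K\Lambda(2T)$, and (\ref{red}) follows by induction.

\emph{Step 2: the limit.} Take any sequence $T_j\to\infty$. After passing to a subsequence, $\phi_j=\phi(0,T_j)$ tends to some $\phi_h\in[-\infty,\infty]$. The boosted functions
\[
X^j(y,z)=X\big(y/\Lambda(T_j),\,T_jz\big)-(0,\phi_j,0)
\]
solve (\ref{sys}) with $S$ replaced by $S(\phi_j+\cdot)/W(\phi_j)^2$, which converges to $\bar S$.

Fix $L<\xi_*/2$ and put $\epsilon=2^{-i}$. On $[0,L]\times[\epsilon,2]$ the difference $Y=X^j-\bar X(yz)$ satisfies the differential inequality of Lemma \ref{goursat}. Here $C_0$ is independent of $i$ and $j$, and $\eta\to0$ as $j\to\infty$. By (\ref{dyadic}), the data of $Y$ on $y=0$ tend to zero as $j\to\infty$. Also $\Lambda(\epsilon T_j)\le(2/3)^i\Lambda(T_j)$ for large $j$. If $\delta(3/2)^i\ge L$, it follows from (\ref{red}) that
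\[
|Y_y(y,\epsilon)|\le K(2/3)^i+C\epsilon\qquad\mbox{for }0\le y\le L.
\]
Apply Lemma \ref{goursat}, followed by Gronwall's inequality for $Y_y$ in the variable $z$. Letting $j\to\infty$ and then $i\to\infty$, we conclude that on $[0,L]\times[\frac12,2]$
\begin{equation}\label{conv}
\sup\big(|Y|+|Y_y|\big)+\int\sup_y|Y_z|\,dz\to0.
\end{equation}

\emph{Step 3: identification of the limit.} The radius of $X^j$ increases with $y$, so $\bar X$ has $\dot r\ge0$ on $[0,\xi_*)$. By Lemma \ref{grow}, $L$ may be taken arbitrarily large, and the radius of $\bar X$ is unbounded. Since $L/\Lambda(T_j)\to0$, the original function $r$ is unbounded on every strip.

By (\ref{mono}) and (\ref{bounds}), $\int w^2d\ln r\le\ln(M_\infty/M_0)$ on each segment $z=1$, $0\le y\le L$. If $\phi_h$ were infinite, $w^2$ would converge uniformly on these segments to $\alpha^2$ or $\beta^2$. This is impossible for large $L$, so $\phi_h$ is finite.

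The mass depends on derivatives only through the product $r_yr_z$. By (\ref{conv}), for each $y$ it converges in $L^1(dz)$ to the mass of the static solution. The latter is therefore at most $M_\infty$, and Lemma \ref{unique} shows that the limit is (\ref{ST}). Its mass is the constant $r_+^{n-1}$. Since $M$ is monotone in $y$ and in $z$, it converges uniformly on $z=1$. On this segment the limit has $\phi=0$ and $r_y>0$, so (\ref{conv}) also gives $\phi\to0$ and $\phi_u/r_u\to0$ uniformly.

The sequence $T_j$ was arbitrary, so the convergence in (B) follows. Finally $\Lambda(T)/T\to1$, and (\ref{red}) gives $r_y(0,z)\le Cz$ for large $z$. Hence $\int dz/r_y=\infty$, which is the last claim.
\eop

\heading{Global structure}
We now prove parts (a) and (b) of the theorem, following the first singularity scheme of \cite{daf,dh}. Put $\kappa=-\Omega^2/(4r_u)$ and, where $r_v>0$, $\gamma=\Omega^2/(4r_v)$. Then $r_v=\kappa A$ and $r_u=-\gamma A$. By (\ref{ray}),
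\begin{equation}\label{kg}
\partial_u\ln\kappa=r\phi_u^2/r_u,\qquad \partial_v\ln\gamma=r\phi_v^2/r_v.
\end{equation}
By Lemma \ref{far}, $\ln\kappa$ varies by at most $CR^{1-n}$ along an ingoing segment in $\mathcal R\cap\{r\ge R\}$, for any $R\ge R_0$. The same holds for $\ln\gamma$ along an outgoing segment.

\emph{Extension.} Let $P\in\{u\le0,\ u+v\ge0\}$, and suppose that $r_v\ge0$ on $J^-(P)\cap\mathcal Q$. We claim that $P\in\mathcal R$. Otherwise $J^-(P)$ contains a point $(u_*,v_*)\notin\mathcal Q$ the rest of whose past lies in $\mathcal R$. In that past $r\le r(-v_*,v_*)$. The outgoing ray ending at $(u_*,v_*)$ is therefore in case (A) of Proposition \ref{boost}, and $X_{uv}$ is integrable on a small diamond with this top vertex. Since $X$ is smooth on the two past edges of the diamond, $X$, $\int|X_u|du$ and $\int|X_v|dv$ are bounded in it. Gronwall's inequality for (\ref{wave}) then bounds $X_u$ and $X_v$. By the standard continuation criterion for semilinear wave equations, the solution extends to $(u_*,v_*)$. This is a contradiction.

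\emph{Escape.} We claim that a ray $u=u_1$ escapes if it contains a point of $\mathcal R$ with $r\ge R_0$. Let $v_2$ be the supremum of those $v$ for which $(u_1,v)\in\mathcal R$. If $v_2$ is finite, then $(u_1,v_2)\in\mathcal R$ by the extension property. On the ingoing segment from $\Sigma$ to this point we have $r\ge R_0$, hence $a\ge\frac12$ and $r_v>0$. So $\mathcal R$ contains later points of the ray, which is absurd. Thus $v_2=\infty$. For large $v$, Lemma \ref{far} and (\ref{kg}) give $r_v(u_1,v)\ge C^{-1}r_v(-v,v)$. The integral of the right side diverges by (i), and the claim follows.

\emph{The horizon.} Rays starting far out on $\Sigma$ escape. If one ray escapes, so do all rays with smaller $u$, because $r_u<0$. By (\ref{ray}), $r_v>0$ along every escaping ray. The escape criterion then shows that the set of escaping $u$ is open in $(-\infty,0]$. Under the hypothesis of the theorem it is therefore an interval $(-\infty,u_H)$. Note that if the boundary is marginally trapped, then $r_v\le0$ on $u=0$ by (\ref{ray}), so the hypothesis holds.

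By continuity and the extension property, the whole ray $u=u_H$ lies in $\mathcal R$. It does not escape, so $r<R_0$ along it, and $r$ increases to a limit $r_+$. Case (A) of Proposition \ref{boost} is excluded, because all earlier rays escape. Hence the horizon is future complete and (B) holds.

\emph{Convergence.} The coordinates in part (b) are given by $d\tau=2\kappa(u_H,v)dv$ and $e^\sigma=\kappa/\kappa(u_H,v)$. By (B), $\tau\to\infty$. By (\ref{kg}), $\partial_r\sigma=r\phi_r^2$ along ingoing rays. For each $R$, (B) shows that $\phi$, $\sigma$ and $A-A_+$ tend to zero uniformly in $r\le R$. For $r\ge R\ge R_0$, Lemma \ref{far} bounds $|\phi|$, $|A-A_+|$ and $|\sigma(r)-\sigma(R)|$ by $CR^{-k}$. Letting $R\to\infty$ proves (b).

\emph{Null infinity.} For $u<u_H$ the limit $\gamma_\infty(u)=\lim_{v\to\infty}\gamma$ exists and is continuous. Define $t$ by $dt=\gamma_\infty du$. Since the two dimensional metric is $-4\gamma^2A\,du^2-4\gamma\,du\,dr$, Bondi time is $2t$. Fix $R>R_0$. Along the curve $r=R$ we have $\gamma\,du=\kappa\,dv$, and $v\to\infty$ as $u\to u_H$. By (\ref{kg}), $\gamma\le\gamma_\infty$ and $\kappa\ge\kappa(u_H,v)$. Thus $2\,dt\ge d\tau$ on this curve, and $t\to\infty$. This completes the proof of (a).

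\heading{The Bondi mass}
By (B), the mass on the horizon increases to $r_+^{n-1}$. The Bondi mass $M_B(u)=\lim_{v\to\infty}M$ is nonincreasing. It is also the limit of $m$, because $Z\to0$ in the proof of Lemma \ref{far}. To prove (c) we must show that no energy lingers at large distances. We use a truncated version of the $r$-weighted estimate of \cite{rp}.

Work in $r\ge R$, where $R$ is large and fixed, and set $t=0$ on the ray that meets $\Sigma$ at $r=R$. Let $\psi=r^{n/2}\phi$ and $\chi=\psi_v/r_v$. By (\ref{wave}) and (\ref{Av}),
\[
\psi_{uv}=-\gamma r_v\frac{V\psi}{r^2},\qquad
V=-\frac{S'}{2\phi}+\frac n2S-\frac{n^2}4A=V_0+O(r^{-k}),\qquad
V_0=(\alpha\beta-k)^2+c\alpha^2\beta^2-\frac14.
\]
In the round case $V_0>0$, and for $n=7$ it is the coefficient $99/4$ found in \cite{src}. In the squashed case $V_0=-5/36$.

For $T\ge1$ take $f=r/(r+T)$. Then
\begin{equation}\label{mult}
\partial_u(fr_v\chi^2)=-\gamma r_v\left[Af'\chi^2+\frac{2fV}{r^2}\psi\chi-\frac fr\big(S-(n-1)A\big)\chi^2\right].
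\end{equation}
The quantities $\gamma/\gamma_\infty-1$, $A-1$ and $S-(n-1)A$ are $O(r^{1-n})$. Also $f\le r/T$ and $f'\le1/T$. So the right side of (\ref{mult}) equals
\[
-\gamma_\infty r_v\left[f'\chi^2+V_0\frac f{r^2}\,\partial_r(\psi^2)+O\big(T^{-1}R^{-k}\big)\Big(\chi^2+\frac{\psi^2}{r^2}\Big)\right],
\]
where $\partial_r$ is taken along the outgoing ray. Define
\[
I(t)=\int_R^\infty f\chi^2dr,\qquad J(t)=\int_R^\infty\chi^2dr.
\]
Both are bounded, by Lemma \ref{far}. We use Hardy's inequality and two properties of the weight:
\[
\int_R^\infty\frac{\psi^2}{r^2}dr\le4J+\frac2R\psi(t,R)^2,\qquad
f'\ge\frac{1-2f}T,\qquad
0\le-\Big(\frac f{r^2}\Big)'\le\frac1{Tr^2}.
\]

Integrate (\ref{mult}) over the part of $r\ge R$ between the rays labelled $0$ and $t$, and integrate the $V_0$ term by parts in $r$. The flux of $fr_v\chi^2$ through $r=R$ has the favourable sign. The boundary term at infinity vanishes, since $\psi^2=O(r)$. The bulk term containing $V_0$ costs at most $\frac59J/T$, plus a term at $r=R$. For $R$ large, independently of $T$, we obtain
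\[
I(t)+\frac1{3T}\int_0^tJ\,dt'\le I(0)+\frac2T\int_0^tI\,dt'+\frac{C_R}T\int_0^t\phi(t',R)^2dt'.
\]
Gronwall's inequality on $[0,T]$ yields
\[
\frac1{3T}\int_0^TJ\,dt\le e^2\left(I(0)+\frac{C_R}T\int_0^T\phi(t,R)^2dt\right).
\]
As $T\to\infty$, $I(0)\to0$ by dominated convergence, and the last term tends to zero by (b). Hence $J\to0$ along a sequence of times tending to infinity. By (\ref{Mv}) and Hardy's inequality,
\[
0\le M_B-M(t,R)\le C\int_R^\infty\Big(\chi^2+\frac{\psi^2}{r^2}\Big)dr\le C_R\big(J(t)+\phi(t,R)^2\big).
\]
Since $M(t,R)\to r_+^{n-1}$ by (B), and $M_B$ is monotone, we conclude that $M_B\to r_+^{n-1}$. Together with (\ref{bounds}), this proves (c) and completes the proof of the theorem.

\heading{Final remarks}
The authors of \cite{src} asked what dynamical role the second static solution plays. The squashed case of the theorem gives an answer. Among data of finite mass relative to the $Spin(7)$ cone and without antitrapped spheres, this solution attracts every black hole exterior.

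They also asked for an elementary proof that their integral formula for the total mass of regular time-symmetric data is nonnegative. In their variables $W=(5e^{2B}+2e^{-5B})/7$ and $c=56/25$. Adding to their integrand the derivative of $r^6(W^2-1)\exp(-3\int_r^\infty\varrho B'^2d\varrho)$, which vanishes at both ends, and using (\ref{W}), we find
\[
m(\infty)=\int_0^\infty r^5\left[\frac13\Big(3rWB'+\frac{dW}{dB}\Big)^2+\frac{56}{75}\Big(\frac{dW}{dB}\Big)^2\right]
\exp\Big(-3\int_r^\infty\varrho B'^2d\varrho\Big)dr\ \ge0.
\]
Similarly, for a marginally trapped boundary, $M_0\le M_\infty$ is the Penrose inequality requested in \cite{src}. In the asymptotically flat case only the elementary proof of this inequality is new. The time-symmetric case is in \cite{kk}, and a proof without symmetry has been announced in \cite{oai}.

Some questions remain. Our argument gives no rate of convergence, so it does not describe the quasinormal ringing seen in \cite{src}. Nor does it settle weak cosmic censorship. It excludes singularities in the exterior once a trapped sphere is present, but it says nothing about a singularity at the centre of a solution in which no sphere becomes trapped. The critical solutions observed in \cite{src} are expected to be of that kind.

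\end{document}
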